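\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{fact}[lem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{rmk}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\lf}{\mathfrak l}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\uu}{\mathfrak u}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Xc}{\mathcal X}
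\newcommand{\Zc}{\mathcal Z}
\newcommand{\q}{\mathsf q}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\CO}{CO}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ad}{ad}

\title[Kobayashi-hyperbolic flag structures]{Rigidity of Kobayashi-hyperbolic manifolds modelled on flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N=G/P$, where $G$ is a split simple Lie group of type $A$, $D$ or $E$ and $P$ is a maximal parabolic subgroup, and assume that $N$ is not a projective space. We prove that a closed manifold locally modelled on $N$ either contains an entire photon, or develops as a covering onto one explicit homogeneous domain of $N$. The same holds for the manifold of isotropic $k$-planes of $\R^{p,q}$ when $k\le\min(p,q)-2$. Nothing is assumed on the developing map or on the holonomy.

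This classifies the closed Kobayashi-hyperbolic manifolds and the $\Rc$-proper divisible domains of these geometries. For Grassmannians and the other Nagano spaces in the list, the domain is the noncompact dual symmetric space. In the remaining cases it is a real form of a period domain, and it is not proper.
\end{abstract}

\maketitle

\section{Introduction}

Kobayashi proved that a closed real projective manifold containing no complete affine line is the quotient of a properly convex domain \cite{Kob77}. The hypothesis is intrinsic: it says that the Kobayashi pseudometric of the manifold is a metric. The domains that occur are the divisible convex sets, and most of them are not homogeneous.

Analogous pseudometrics, with \emph{photons} in place of projective lines, were defined by Markowitz in conformal geometry \cite{Mar81}, by van Limbeek--Zimmer in Grassmannians \cite{vLZ19}, and by Galiay in all real-type Nagano spaces \cite{Gal26}. They have mostly been applied to domains that are already known to be bounded or convex in some sense. In this paper we classify the closed manifolds on which the pseudometric is a metric. We do so for a large family of flag manifolds, most of which are not Nagano spaces. In contrast with projective geometry, there is only one universal cover in each case.

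\subsection{Photons and Kobayashi-hyperbolicity}
Let $G$ be a connected simple Lie group with trivial center and Lie algebra $\g$, and let $P$ be a maximal parabolic subgroup.

\begin{definition}\label{def:adm}
The flag manifold $N=G/P$ is \emph{admissible} if one of the following holds:
\begin{enumerate}
\item[(a)] $\g$ is split of type $A$, $D$ or $E$, and $N$ is not a projective space;
\item[(b)] $\g=\mathfrak{so}(p,q)$ and $N$ is the manifold of isotropic $k$-planes of $\R^{p,q}$, with $1\le k\le\min(p,q)-2$.
\end{enumerate}
\end{definition}

This list contains all the irreducible real-type Nagano spaces of higher rank that are not causal flag manifolds, such as the Grassmannians $\Gr_p(\R^{p+q})$ with $p,q\ge2$. It also contains the quotients of split $E_6$, $E_7$ and $E_8$ by each of their maximal parabolic subgroups.

The subgroup $P$ is defined by a simple restricted root $\alpha$. The copy of $\SL(2,\R)$ attached to $\alpha$ moves the base point $o\in N$ along a projective line, whose $G$-translates are the \emph{photons} of $N$ (see \cite{BGLPW24}). Let $M$ be a $(G,N)$-manifold, and let $J\subset\R$ be an interval. A \emph{photon of $M$} is a curve $J\to M$ which, in charts, is a projective parametrization of a piece of photon. It is \emph{entire} if $J=\R$.

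The \emph{Kobayashi pseudometric} of $M$ is the largest pseudometric for which all photons $(-1,1)\to M$ are $1$-Lipschitz, where $(-1,1)$ carries its Hilbert metric. We say that $M$ is \emph{Kobayashi-hyperbolic} if it is a metric. When $N$ is not a Nagano space, the photon directions span only a proper subbundle of $TM$. This subbundle is bracket-generating, so the pseudometric is still finite by Chow's theorem.

\subsection{The model domain}\label{sec:model}
Let $\g=\bigoplus\g_i$ be the grading defined by $\alpha$, and let $\sigma$ be a Cartan involution with $\sigma\g_i=\g_{-i}$. Let $\h$ be the subalgebra fixed by the involution equal to $(-1)^i\sigma$ on $\g_i$, and $H$ the corresponding connected subgroup. The orbit
\[
\D:=H\cdot o
\]
is open in $N$, and the stabilizer of $o$ in $H$ is compact. Hence $\D$ has compact quotients \cite{Bor63}. It is a real form of one of the period domains studied by Griffiths--Schmid \cite{GS69}. When $N$ is a Nagano space, $\D$ is the realization of the noncompact dual symmetric space \cite{Nag65}.

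\begin{ex}
In $\Gr_p(\R^{p+q})$, the domain $\D$ is the set of positive definite $p$-planes of $\R^{p,q}$. In case (b), write $\R^{p,q}=\R^{k,q-k}\oplus\R^{p-k,k}$. Then $H$ is locally isomorphic to $\SO(k,q-k)\times\SO(p-k,k)$, and $\D$ is a component of the set of isotropic $k$-planes projecting onto a positive definite $k$-plane of the first factor.
\end{ex}

\subsection{Rigidity}
Our main result is:

\begin{thm}\label{thm:main}
Let $N=G/P$ be an admissible flag manifold and let $M$ be a closed connected $(G,N)$-manifold. The following are equivalent:
\begin{enumerate}
\item $M$ is Kobayashi-hyperbolic;
\item $M$ has no entire photon;
\item the developing map of $M$ is a covering map onto a $G$-translate of $\D$.
\end{enumerate}
\end{thm}

For instance, let $p,q\ge 2$. A closed manifold locally modelled on $\Gr_p(\R^{p+q})$ is either a quotient of the symmetric space of $\SO(p,q)$, or it contains a curve developing onto a whole affine line of matrices with rank-one direction.

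Following \cite{vLZ19,Gal26}, a domain $\Omega\subset N$ is \emph{$\Rc$-proper} if it does not contain a photon minus a point, and \emph{strongly $\Rc$-proper} if its closure contains no photon. It is \emph{proper} if it is bounded in an affine chart, which implies strong $\Rc$-properness. We call $\Omega$ \emph{divisible} if a discrete subgroup of $G$ acts properly and cocompactly on it.

\begin{cor}\label{cor:domains}
In an admissible flag manifold $N$, the $\Rc$-proper divisible domains are exactly the $G$-translates of $\D$. If $N$ is not a Nagano space, none of them is strongly $\Rc$-proper.
\end{cor}

\subsection{Earlier work}
Van Limbeek and Zimmer conjectured that proper divisible domains are symmetric, except in real projective spaces and conformal spheres (see \cite{vLZ19} and the formulation in \cite{Gal26}). They proved this for domains of $\Gr_p(\R^{2p})$ that are bounded and convex in an affine chart. Zimmer settled the case of nonmaximal parabolic subgroups \cite{Zim18}, Galiay that of causal flag manifolds \cite{Gal24}, and Chalumeau--Galiay that of Einstein universes \cite{CG24}. For admissible flag manifolds, the conjecture is the special case of Corollary~\ref{cor:domains} where $\Omega$ is proper.

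Less is known without properness. In higher-rank real-type Nagano spaces, Galiay proved that a strongly $\Rc$-proper, dually convex, divisible domain is not Gromov hyperbolic \cite{Gal26}. Chalumeau proved the equivalence of (1) and (2) for closed conformal manifolds \cite{Cha25}. He asked whether (3) follows in the flat Lorentzian case, and proved that it does when the developing image lies on one side of a spacelike hyperplane. For holomorphic structures modelled on Hermitian symmetric spaces, a uniformization theorem was obtained by Kobayashi--Ochiai under the assumption of a K\"ahler--Einstein metric \cite{KO81}.

\begin{rmk}
Our proof needs $N$ to contain many Einstein universes of signature $(r,s)$ with $r,s\ge2$. It does not apply to causal flag manifolds, and so does not address the Lorentzian question of \cite{Cha25}.
\end{rmk}

\subsection{Strategy}
The Einstein universes contained in $N$ define foliations of compact bundles over $M$. The leaves are conformally flat, but we know no automorphism of them and no supporting hypersurface of their boundary. We study a leaf through the hypersurface formed by the endpoints of its photons.

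We first show that every blow-up of this hypersurface is lightlike. This step borrows a sign argument from \cite{CG24}. We deduce that the hypersurface is ruled by photon segments of uniform size, a statement in the spirit of the involutivity theorem of \cite{KS90}. It allows us to rescale along almost every photon without degeneration, as in \cite{Ben60,Fra89,vLZ19}, and the limit leaves are covered by products of two hyperbolic spaces. The same estimate makes the photon flow recurrent, so all leaves are of this form. Finally, we assemble the metrics of the leaves into a reduction of the structure of $M$ to $H$, using Kostant's computation of Lie algebra cohomology.

\subsection{Organization of the paper}
Section~\ref{sec:flag} contains reminders on flag manifolds, and Section~\ref{sec:hyp} the first consequences of hyperbolicity. We describe the boundary of the leaves in Section~\ref{sec:bdry} and the limit leaves in Section~\ref{sec:par}. Section~\ref{sec:rec} is devoted to recurrence. In Section~\ref{sec:rig} we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:domains}.

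\section{Flag manifolds and their photons}\label{sec:flag}

In this section we fix notation and recall standard facts. From now on $N$ is admissible, so $\alpha$ is a long root of multiplicity one.

\subsection{The grading}
We set
\[
\lf=\g_0,\qquad \uu=\bigoplus_{i>0}\g_i,\qquad \p=\lf\oplus\uu,\qquad \n=\bigoplus_{i<0}\g_i,\qquad V=\g_{-1}.
\]
The Lie algebra $\n$ is generated by $V$, and $N$ is a Nagano space when $\n=V$. We write $P=L\exp(\uu)$, and let $K_0$ be the maximal compact subgroup of $L$ fixed by $\sigma$, with Lie algebra $\kk_0$.

Let $\Cc\subset V$ be the $L$-orbit of $\g_{-\alpha}\smallsetminus\{0\}$. It spans $V$, and $K_0$ is transitive on its projectivization. The photons through $o$ are the closures of the curves $\exp(\R\theta)o$ with $\theta\in\Cc$. We give $V$ the Euclidean norm defined by $\sigma$ and the Killing form, scaled so that
\begin{equation}\label{eq:at}
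a^\theta_t\cdot o=\exp(\tanh(t)\theta)\,o,\qquad\text{where } a^\theta_t:=\exp\big(t(\theta-\sigma\theta)\big)\in H,
\end{equation}
for every unit vector $\theta\in\Cc$.

Since $\alpha$ is long, the root groups in $\exp(\uu)$ other than that of $\alpha$ fix the photon $\exp(\g_{-\alpha})o$ pointwise. It follows that for $\ell\in L$, $\beta\in\uu$ and $\theta\in\Cc$,
\begin{equation}\label{eq:P}
\ell\exp(\beta)\exp(t\theta)\,o=\exp\Big(\frac{t}{1+t\beta(\theta)}\,\ell\theta\Big)o .
\end{equation}
Here $\beta(\theta)$ is a fixed multiple of the Killing pairing. It depends only on the component of $\beta$ in $\g_1\simeq V^*$.

Fix a unit vector $v\in\g_{-\alpha}$, and let $h_v$ be the coroot with $[h_v,v]=2v$. The eigenvalues of $\ad h_v$ belong to $\{0,\pm1,\pm2\}$, and the eigenspaces for $\pm2$ are $\R v$ and $\R\sigma v$. We get a decomposition
\[
V=\R v\oplus V_1\oplus V_0\oplus V_{-1},
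\]
in which $\R v\oplus V_1$ is an abelian subalgebra. The element $\delta_\lambda=\exp(\log(\lambda)h_v)$ acts by $\lambda^2$ on $v$ and by $\lambda^j$ on $V_j$.

\subsection{Symplecta}
A \emph{plane of $\Cc$} is a two-dimensional subspace contained in $\Cc\cup\{0\}$. Two vectors of such a plane are said to be \emph{collinear}.

Consider a connected subdiagram of the restricted Dynkin diagram that contains $\alpha$. Assume that the associated simple subalgebra $\mathfrak s$ is isomorphic to $\mathfrak{so}(r+1,s+1)$ with $r,s\ge2$, and that $\alpha$ is the root defining the space of isotropic lines. Following Freudenthal, we call the $L$-translates of $V\cap\mathfrak s$ \emph{symplecta}. They are also its $K_0$-translates.

A symplecton $S$ is an abelian subalgebra, and $\Cc\cap S$ is the null cone of a quadratic form $\q$ of signature $(r,s)$. The closure of $\exp(S)o$ is an Einstein universe, on which its stabilizer in $G$ acts conformally. The orbit of $o$ under the group generated by the $a^\theta_t$ with $\theta\in\Cc\cap S$ is a \emph{diamond} $\D_S$. It is conformal to the product $\mathbb H^r\times\mathbb H^s$ with metrics of opposite signs on the factors, see \cite{CG24}. We view it as a subset of $S$.

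A positive definite form $Q$ on a space with an indefinite form $\q$ is \emph{standard} if the eigenvalues of $Q$ with respect to $\q$ are $\pm c$ for some $c>0$. The form $|\cdot|^2$ is standard on each symplecton. A standard form is determined by its values on the null cone, since two forms that agree there differ by a multiple of $\q$.

Removing $\alpha$ from the diagram and marking a neighbour $\alpha'$ in its connected component gives a new pair $(\g',\alpha')$, with objects $V'$, $\Cc'$, $L'$. Its flag manifold is admissible, a projective space, or a Lorentzian Einstein universe. In the second case $V'$ has no symplecta. In the third we declare $V'$ to be its only symplecton.

\begin{fact}\label{fact:symp}
\begin{enumerate}
\item The space $V_1$ is the direct sum of the spaces $V'$, and $V_1\cap\Cc$ is the union of the cones $\Cc'$. The planes of $\Cc$ containing $v$ are the $\R v\oplus\R e$ with $e\in V_1\cap\Cc$. Any two elements of $\Cc$ are joined by a chain of planes.
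\item The stabilizer $L_v$ of $\R v$ in $L$ embeds as a closed subgroup of $\GL(\R v\oplus V_1)$. Its unipotent radical consists of the maps $v\mapsto v$, $y\mapsto y+p(y)v$ with $p\in V_1^*$, and preserves each symplecton containing $v$. The identity component of its Levi factor acts as the product of $\R_{>0}$ on $\R v$ and of the identity components of the groups $L'$ on the $V'$.
\item Two commuting elements of $\Cc$ lie in a common symplecton. Each symplecton of $V'$ is the intersection of $V'$ with a symplecton containing $v$.
\item A noninvertible limit of elements of $L$ in $\operatorname{End}(V)$ vanishes on an element of $\Cc$. The same holds for $L'$, $V'$ and $\Cc'$.
\end{enumerate}
\end{fact}

In case (a), these statements are read off the root system, see for instance \cite{LM03}. Point (4) follows from the $KAK$ decomposition of $L$. For (3), the Bruhat decomposition of $L$ moves two given elements of $\Cc$ into root spaces $\g_{-\alpha}$ and $\g_{-\gamma}$. They commute exactly when the coefficients of $\gamma$ on the neighbours of $\alpha$ have sum at most $2$. The Weyl group of the remaining nodes then moves $\gamma$ into a subdiagram of type $A_3$ with $\alpha$ in the middle, or of type $D_m$ with $\alpha$ as first node.

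In case (b) one has $V=\R^k\otimes\R^{p-k,q-k}$, and $\Cc$ is the set of the $x\otimes e$ with $e$ null. Two elements $x\otimes e$ and $x'\otimes e'$ commute when $x\wedge x'=0$ or $e\perp e'$. The symplecta are the spaces $x\otimes\R^{p-k,q-k}$, and the tensor products of a $2$-plane with an isotropic $2$-plane.

\section{Kobayashi-hyperbolicity}\label{sec:hyp}

From now until the proof of Theorem~\ref{thm:main}, $M$ is a closed connected $(G,N)$-manifold with no entire photon. We fix a Riemannian metric on $M$. In this section we attach to $M$ two continuous functions recording the endpoints of photons.

\subsection{Frames}
A \emph{frame} is a germ of isomorphism from $(N,o)$ to $M$. Frames form a principal $P$-bundle $\Gc\to M$, which is locally identified with $G$. Thus $\Gc$ carries a $\g$-valued Maurer--Cartan form $\omega$ and a local right action of $G$. A set of frames is \emph{bounded} if it is relatively compact in $\Gc$. All the frames of a bounded set are defined on a common neighbourhood of $o$.

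Let $A$ be a contractible subset of an abelian subspace of $V$, with $0\in A$. A frame $f$ \emph{extends along $A$} if the germ $f$ can be continued along the paths of $\exp(A)o$. We then get a frame $f\exp(z)$ for each $z\in A$.

Let $f\in\Gc$ and $\theta\in\Cc$. Continue $f$ as far as possible along the photon $t\mapsto\exp(t\theta)o$, allowing $t$ to pass through $\infty$. As there is no entire photon, we obtain an open interval of $\R\cup\{\infty\}$ with two distinct endpoints. In the coordinate $1/t$, its complement is a compact interval
\[
[\varphi_-(f,\theta),\varphi_+(f,\theta)],\qquad\text{and we set } F:=\varphi_+-\varphi_->0 .
\]
By \eqref{eq:P},
\begin{equation}\label{eq:rule}
\varphi_\pm(f\ell\exp\beta,\theta)=\varphi_\pm(f,\ell\theta)-\beta(\theta).
\end{equation}

\subsection{Continuity}
The first point of the next lemma is Brody's argument \cite{Bro78}. Its conformal version is in \cite{Cha25}.

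\begin{lem}\label{lem:brody}
\begin{enumerate}
\item There is $C>0$ such that $\|\gamma'(0)\|\le C$ for every photon $\gamma\colon(-1,1)\to M$.
\item The functions $\varphi_\pm$ are continuous on $\Gc\times\Cc$.
\end{enumerate}
\end{lem}

\begin{proof}
If (1) fails, there are photons $\gamma_k$ defined near $[-1,1]$ with $\|\gamma_k'(0)\|\to\infty$. After a homography of $(-1,1)$, the function $(1-t^2)\|\gamma_k'(t)\|$ is maximal at $0$. After rescaling, $\gamma_k$ is defined on $(-R_k,R_k)$ with $R_k\to\infty$, and satisfies $\|\gamma_k'(0)\|=1$ and $\|\gamma_k'(t)\|\le(1-t^2/R_k^2)^{-1}$. A subsequence converges to a curve $\gamma\colon\R\to M$. In a chart near $\gamma(0)$ we can write $\gamma_k(t)=g_k\exp\big(\frac{\mu_kt}{1+c_kt}v\big)o$, with $(g_k)$ bounded in $G$. The bounds on the speed force $\mu_k^{\pm1}$ and $c_k$ to be bounded. So $\gamma$ is an entire photon, a contradiction.

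For (2), let $(f_k,\theta_k)\to(f,\theta)$. If $f$ extends along a compact arc of its photon, so does $f_k$ for large $k$. Conversely, suppose that infinitely many $f_k$ extend along a given open interval containing $0$. By (1) the corresponding curves of $M$ are equicontinuous, and their limit shows that $f$ extends along this interval.
\end{proof}

Fix a $K_0$-invariant compact set $\Kc\subset\Gc$ meeting every fiber. Each frame can be written $f=h\ell\exp\beta$ with $h\in\Kc$. We write $\asymp$ for equality up to bounded positive factors.

\begin{lem}\label{lem:basic}
Let $f=h\ell\exp\beta$ as above and $\theta\in\Cc$.
\begin{enumerate}
\item One has $F(f,\theta)\asymp|\ell\theta|$.
\item If $f$ extends along $(-\varepsilon,\varepsilon)\theta$, then $|\ell\theta|$ and $|\beta(\theta)|$ are at most $C/\varepsilon$, where $C$ depends only on $M$ and $\Kc$.
\item Let $A\ni0$ be a contractible open subset of an abelian subspace spanned by elements of $\Cc$. Suppose that $f_k\to f$, and that each compact subset of $A$ lies, for large $k$, in a set along which $f_k$ extends. Then $f$ extends along $A$.
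\end{enumerate}
\end{lem}

\begin{proof}
Points (1) and (2) follow from \eqref{eq:rule} and the continuity of $\varphi_\pm$, since $|\varphi_\pm(f,\theta)|\le1/\varepsilon$ in (2). In (3), the maps to $M$ defined by the $f_k$ are locally uniformly Lipschitz on $A$ by (2). Their limit is the required continuation.
\end{proof}

\section{Structure of the boundary of the leaves}\label{sec:bdry}

In this section and the next one, we fix a symplecton $S$ containing $v$. The goal here is Proposition~\ref{prop:rescale}, which says that rescaling along a photon does not degenerate.

\subsection{Leaves}
Let $Y$ be the quotient of $\Gc$ by the stabilizer of $S$ in $P$, where $P$ acts on $V$ through $L$. It is a compact manifold. The $G$-translates of the Einstein universe of $S$ define a foliation of $Y$. Its leaves are conformally flat, and their photons project to photons of $M$. We fix a Riemannian metric on $Y$.

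In Sections~\ref{sec:bdry} and~\ref{sec:par}, a frame is a germ of conformal diffeomorphism from $S$ to a leaf. It may be based at any point of $S$. The frames based at $0$ form a principal bundle over $Y$ with group $\CO(S)\ltimes S$. With $\langle\cdot,\cdot\rangle$ the bilinear form of $\q$, this group consists of the maps
\begin{equation}\label{eq:conf}
z\longmapsto\frac{\ell\,(z+\q(z)b)}{1+2\langle b,z\rangle+\q(b)\q(z)},\qquad \ell\in\CO(S),\ b\in S .
\end{equation}
Formula \eqref{eq:rule} and Lemmas~\ref{lem:brody} and~\ref{lem:basic} hold for these frames, with $\beta=2\langle b,\cdot\rangle$.

We use coordinates $(u,y,t)$ on $S$, with $y\in S\cap V_1$, in which
\[
\q(u,y,t)=\q(y)-2ut,\qquad v=(1,0,0),\qquad \delta_\lambda(u,y,t)=(\lambda^2u,\lambda y,t).
\]
We set $w=(0,0,1)$. The form $\q(y)$ is indefinite because $r,s\ge2$. For $p\in S\cap V_1$ we have the isometry
\[
n_p(u,y,t)=\big(u+\langle p,y\rangle+\tfrac t2\q(p),\ y+tp,\ t\big).
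\]

Suppose that a frame extends along the region above the graph of a continuous function. A point of the graph is \emph{singular} if the frame cannot be continued up to this point. The region is locally connected there, so this does not depend on the path of approach. Being nonsingular is an open condition. Hence singular graphs remain singular when the frames and the graphs converge. The continuity of $\varphi_\pm$ also gives:
\begin{equation}\label{eq:seg}
\text{\parbox{.85\textwidth}{\emph{If a null segment has its endpoints in the region and is a limit of null segments contained in the region, then it contains no singular point.}}}
\end{equation}

\subsection{The local graph}
Let $\Xc$ be the set of frames based at $v$ that extend along $(0,1]v$ but not up to $0$. By \eqref{eq:rule}, there is a compact subset of $\Xc$ realizing every point of $Y$ and every null ray at this point.

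Let $f\in\Xc$. For $(y,t)$ small, follow the line parallel to $v$ downwards from $(1,y,t)$, and let $\psi(y,t)$ be the value of $u$ at which the continuation of $f$ stops. The function $\psi$ is continuous and $\psi(0,0)=0$. For small $\varepsilon$, the frame $f$ extends along
\[
W=\{|(y,t)|<\varepsilon,\ \psi(y,t)<u<1+\varepsilon\},
\]
and the graph of $\psi$ is singular.

\begin{lem}\label{lem:graph}
For $\varepsilon$ small enough, there is a neighbourhood $\Theta_0$ of $v$ in the null cone such that:
\begin{enumerate}
\item $z+[0,\frac12]\theta\subset W$ for all $\theta\in\Theta_0$ and all $z\in W$ with $|(y,t)|<\varepsilon/2$ and $u<\frac1{10}$;
\item $\psi$ is Lipschitz on $|(y,t)|<\varepsilon/3$;
\item $\psi(\cdot,t)$ is convex along null lines.
\end{enumerate}
The number $\varepsilon$, the set $\Theta_0$ and the Lipschitz constant are uniform on compact subsets of $\Xc$.
\end{lem}

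\begin{proof}
Take $\varepsilon$ such that $|\psi|<\frac1{20}$. For $\theta$ close to $v$, the segment $z+\tau v+[0,\frac12]\theta$ lies in $W$ when $\tau=\frac1{10}$, and its endpoints lie in $W$ for all $\tau\in[0,\frac1{10}]$. By \eqref{eq:seg} it never touches the graph as $\tau$ decreases to $0$. This proves (1).

A linear form that vanishes at $v$ and is nonnegative on $\Theta_0$ is a multiple of $t$. But $t$ changes sign on $\Theta_0$, since $\q(y)$ is indefinite. So $v$ is interior to the convex cone spanned by $\Theta_0$, and (2) follows from (1).

If $e\in S\cap V_1$ is null, all the lines of an affine plane directed by $v$ and $e$ are null. If $\psi$ were not convex along $e$, a segment of such a plane, with endpoints above the graph, would touch the graph from above. This contradicts \eqref{eq:seg}.
\end{proof}

\begin{lem}\label{lem:twice}
Let $\psi$ be a continuous function on an open set of $\R^n$ that is convex in each coordinate separately. Then $\psi$ has a second-order Taylor expansion at almost every point.
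\end{lem}

\begin{proof}
The Laplacian of $\psi$ is a measure. A function whose Laplacian is a measure has a second-order Taylor expansion in the $L^1$ sense almost everywhere (\cite{CZ61}, see \cite[\S4]{ABC14}). At such a point $x$, there is an affine function $l$ such that the functions $\lambda^{-2}(\psi-l)(x+\lambda\,\cdot)$ converge in $L^1_{\rm loc}$ to a quadratic form. They are separately convex, hence locally bounded above by the submean inequality, and then locally uniformly Lipschitz. So they converge locally uniformly.
\end{proof}

\subsection{Blow-ups}
Fix $f\in\Xc$. A \emph{blow-up} is a limit $U$ of sets $\lambda_k^{-1}(W-z_k)$, where $\lambda_k\to0$ and the $z_k$ lie on the graph of $\psi$ over $|(y,t)|\le\varepsilon/4$. Convergence means locally uniform convergence of the graphs.

A blow-up is the region above a Lipschitz graph passing through $0$. It is stable under adding positive multiples of $\Theta_0$, and satisfies Lemma~\ref{lem:graph}.(3). The set of blow-ups is stable under dilations, under limits, and under $U\mapsto U-z$ for $z\in\partial U$.

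We say that $U$ is \emph{lightlike} if it is invariant under the translations of $I^\perp$, for some nonzero totally isotropic subspace $I$. In that case $v\notin I^\perp$, so $I^\perp$ has a totally isotropic complement containing $v$. By Lemma~\ref{lem:graph}.(3), $U$ is then convex.

\begin{lem}\label{lem:deg}
Let $U$ be a blow-up. Either $U$ is lightlike, or some frame extends along $U$ with singular boundary.
\end{lem}

\begin{proof}
Fix $x\in U$, and let $f_k$ be the germ at $0$ of $z\mapsto f(z_k+\lambda_k(x+z))$. Write $f_k$ as a bounded frame $h_k$ composed with a map \eqref{eq:conf} with data $(\ell_k,b_k)$. These data are bounded by Lemma~\ref{lem:basic}.(2), so we may assume that $(h_k,\ell_k,b_k)\to(h,T,b)$. If $T$ is invertible, then $(f_k)$ converges, and the second alternative holds by Lemma~\ref{lem:basic}.(3). Otherwise $T$ is a singular limit of conformal maps, so $\ker T=I^\perp$ with $I$ totally isotropic.

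Let $\theta$ be null and close to $v$. By Lemma~\ref{lem:graph}.(1), the photon through $z_k+\lambda_kx$ with direction $\theta$ meets a fixed compact subset of $W$. So its two endpoints stay a definite distance apart. The backward one is at distance $O(\lambda_k)$ from $z_k+\lambda_kx$. After rescaling, $\varphi_+(f_k,\theta)\to0$, while $F(f_k,\theta)$ stays away from $0$. Hence $T\theta\ne0$, so $I\ne0$, and \eqref{eq:rule} gives
\[
2\langle b,\theta\rangle=\varphi_+(h,T\theta).
\]
Thus $\langle b,\cdot\rangle$ is constant along the fibers of $T$ in an open subset of the null cone. The tangent space to the fiber at $\theta$ is $I^\perp\cap\theta^\perp$, so $b\in I+\R\theta$. Varying $\theta$, we get $b\in I$.

The maps \eqref{eq:conf} therefore converge to $z\mapsto Tz/(1+2\langle b,z\rangle)$, uniformly near each compact subset of $I^\perp$. This limit vanishes on $I^\perp$. So for large $k$, the frame $f_k$ extends along a fixed neighbourhood of any given segment of $I^\perp$. As the graph of $\psi$ is singular, $x+I^\perp\subset U$.

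The differential of the limit map has kernel $I^\perp$ at all points near $0$. So the argument, applied at a point near $x$, gives the same subspace $I$. The size of this neighbourhood is locally uniform in $x$, and $U$ is connected. Hence $U+I^\perp\subset U$.
\end{proof}

The next proposition rules out the second alternative.

\begin{prop}\label{prop:light}
Every blow-up is lightlike.
\end{prop}

\begin{proof}
Suppose that $U$ is a blow-up that is not lightlike. By Lemma~\ref{lem:deg}, a frame extends along $U$ with singular boundary. Let $C$ be the interior of the convex cone $\{x: U+\R_{>0}x\subset U\}$. It contains $v$. Its closure contains no null line, since $M$ has no entire photon. Let $\Theta$ be the component of $v$ in the set of null vectors of $C$, and $\partial\Theta$ its boundary in the set of nonzero null vectors. Let $U'$ be a limit of $\lambda U$ as $\lambda\to0$. It is a blow-up, and $U'+\overline C\subset U'$.

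\smallskip\noindent\emph{Step 1: $\partial\Theta\subset\partial U'$.}
Let $\Pi$ be a totally isotropic plane containing some $\theta\in\Theta$. The set $U$ is a Lipschitz epigraph in the direction $\theta$. By \eqref{eq:seg}, its slices parallel to $\Pi$ are epigraphs of convex functions of one variable. Any two of these functions differ by a bounded amount, so the slices all have the same asymptotic cone, namely $\overline C\cap\Pi$. Therefore $U'\cap\Pi=C\cap\Pi$, and $\partial\Theta\cap\Pi\subset\partial U'$.

The sets $\partial\Theta\cap\Pi$ have dense union in $\partial\Theta$. Indeed, a point of $\Theta$ close to $m\in\partial\Theta$ can be joined to $m$ by a short chain of segments of the null cone, and the first point where this chain leaves $\Theta$ lies in such a set. Step 1 follows.

\smallskip\noindent\emph{Step 2: supporting hyperplanes.}
Let $\Xi=\{\eta:\langle\eta,\cdot\rangle\ge0\text{ on }U'\}$. For $m\in\partial\Theta$, we claim that $\Xi_m:=\Xi\cap m^\perp$ is nonzero and totally isotropic. The set $U'+\R m$ is the increasing union of the sets $U'-\tau m$ for $\tau>0$, which are blow-ups by Step 1. So it is a blow-up. It contains null lines, hence is lightlike by Lemma~\ref{lem:deg}. It is thus convex, is invariant under some $I^\perp$, and has $0$ in its boundary. Its dual cone is $\Xi_m$, so $\{0\}\neq\Xi_m\subset I$.

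Let $C'=\{x:\langle\eta,x\rangle>0\text{ for all }\eta\in\Xi\smallsetminus\{0\}\}$. This open convex cone contains $\Theta$ and misses $\partial\Theta$. So $\Theta$ is a component of the set of null vectors of $C'$.

\smallskip\noindent\emph{Step 3: points with a non-null supporting hyperplane.}
Let $\Theta^*=\{\xi:\langle\xi,\cdot\rangle\ge0\text{ on }\Theta\}$, and let $A$ be the set of nonzero $m\in\overline\Theta$ that are orthogonal to a non-null $\xi\in\Theta^*$. As $\Theta$ is open in the null cone, $A\subset\partial\Theta$. We claim that $m\in\Xi$ or $-m\in\Xi$ for each $m\in A$.

Suppose not. The tangent cone to $C'$ at $m$ is dual to $\Xi_m$, so $m^\perp$ meets its interior. The null cone is then transverse to $\partial C'$ at $m$. Near $m$, its intersection with $C'$ is a Lipschitz epigraph in the null cone. This set is connected, hence contained in $\Theta$. It follows that $\langle\xi,\cdot\rangle\ge0$ on the intersection of $m^\perp$ with the tangent cone, so it vanishes on $m^\perp\cap\Xi_m^\perp$. Thus $\xi$ lies in the span of $m$ and $\Xi_m$, which is totally isotropic. This is a contradiction.

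\smallskip\noindent\emph{Step 4: $A$ and $\Theta$ span the same closed convex cone.}
Since $\overline C$ contains no null line, no nontrivial positive combination of nonzero elements of $\overline\Theta$ vanishes. So $\Theta^*$ has an interior point $\xi_0$. The non-null vectors are dense in $\partial\Theta^*$, because no open piece of the null cone is a convex hypersurface when $r,s\ge2$.

Suppose that some $\xi_1\notin\Theta^*$ is nonnegative on $A$. The segment $[\xi_0,\xi_1]$ meets $\partial\Theta^*$ at a vector that is positive on $\overline A\smallsetminus\{0\}$. So is a nearby non-null $\xi\in\partial\Theta^*$. But $\xi$ is orthogonal to a nonzero element of $\overline\Theta$, which then belongs to $A$. This is a contradiction.

\smallskip\noindent\emph{Step 5: signs.}
As in \cite{CG24}, we split $A$ into the two sets $A_\pm=A\cap\pm\Xi$. The elements of $A_+$ are nonnegative on $\overline\Theta$ and those of $A_-$ are nonpositive, so $A_+\perp A_-$. If $m\in A_+$, then $-A_-\subset\Xi_m$ is totally isotropic, and symmetrically. If both sets were nonempty, $A$ would be totally isotropic, whereas it spans $S$ by Step 4. So one of them is empty. By Step 4, $\q$ does not change sign on the convex cone spanned by $\Theta$. This is absurd, as the null vector $v$ is interior to this cone.
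\end{proof}

\subsection{Photons in the boundary}
We write $\nabla$ for the gradient in $y$ with respect to $\q$. The covector $du-d\psi$ is null exactly when $\partial_t\psi+\frac12\q(\nabla\psi)=0$. Let $\psi_\eta$ be the mollification of $\psi$ at scale $\eta$. Then
\begin{equation}\label{eq:HJ}
\partial_t\psi_\eta+\tfrac12\q(\nabla\psi_\eta)\longrightarrow0\quad\text{uniformly on }|(y,t)|\le\varepsilon/4,\text{ as }\eta\to0 .
\end{equation}
Indeed, otherwise we could blow up at the scales $\eta$, and get a blow-up in which an average of conormals is not null. But the conormals of a lightlike blow-up all lie in one totally isotropic subspace.

\begin{prop}\label{prop:char}
Let $f\in\Xc$, and assume that $\psi(y,0)=\langle p,y\rangle+Q(y)+o(|y|^2)$ for a quadratic form $Q$. Then the null segment $(-\varepsilon',\varepsilon')\,n_pw$ lies in the graph of $\psi$. The constant $\varepsilon'>0$ does not depend on $Q$, and is uniform on compact subsets of $\Xc$.
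\end{prop}

\begin{proof}
By Lemma~\ref{lem:graph}, $p$ is bounded, so after composing with $n_p$ we may assume that $p=0$. We must show that $c:=\psi(0,t_1)$ vanishes for $|t_1|<\varepsilon'$. Changing the signs of $t$ and $\q$ if needed, we take $t_1>0$. By continuity we may assume that $R:=Q+\q/2t_1$ is nondegenerate.

For small $y$, consider the differential equation
\[
\zeta'(t)=\frac{\nabla\psi_\eta(\sqrt{t_1-t}\,\zeta,\,t)}{2\sqrt{t_1-t}},\qquad \zeta(0)=\frac y{\sqrt{t_1}} .
\]
If $\Lambda$ bounds $|\nabla\psi|$, then $|\sqrt{t_1-t}\,\zeta(t)|\le|y|+\Lambda t_1$. So for a uniform $\varepsilon'$, the solution exists on $[0,t_1]$ and stays in the region where \eqref{eq:HJ} holds. The maps $y\mapsto\zeta(t)$ are injective. Let $Z(y)=\zeta(t_1)$. A direct computation gives
\[
\frac d{dt}\Big(\psi_\eta(\sqrt{t_1-t}\,\zeta,t)+\tfrac12\q(\zeta)\Big)=\partial_t\psi_\eta+\tfrac12\q(\nabla\psi_\eta).
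\]
Set $g(y)=\psi(y,0)+\q(y)/2t_1$ and $g_1=c+\q/2$. By \eqref{eq:HJ}, $g_1\circ Z\to g$ uniformly near $0$ as $\eta\to0$.

Suppose that $c\ne0$. We have $g=R+o(|y|^2)$. Choose small closed discs $B_\pm$ centered at $0$ in complementary subspaces on which $\pm R$ is positive definite. Then $\pm g\ge0$ on $B_\pm$, and $\pm g\ge3\kappa$ on $\partial B_\pm$ for some $\kappa\in(0,|c|)$. For small $\eta$,
\[
\pm g_1>-\kappa\ \text{ on }Z(B_\pm),\qquad \pm g_1>2\kappa\ \text{ on }Z(\partial B_\pm).
\]
The discs $Z(B_+)$ and $Z(B_-)$ have intersection number $\pm1$. The only critical value of $g_1$ is $c$, so its descending Euclidean gradient flow pushes $Z(B_-)$ into $\{g_1<-\kappa\}$, which is disjoint from $Z(B_+)$. During this homotopy, the boundary of each disc stays disjoint from the other disc. This contradicts the invariance of the intersection number.
\end{proof}

\subsection{Rescaling along a photon}
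Along a photon $\gamma$ of a leaf, consider the quotient of the tangent bundle of the leaf by $\gamma'^\perp$. This line bundle has a canonical flat connection. Indeed, in the projective model of the Einstein universe, the photon is $\mathbb P(\Pi)$ for an isotropic plane $\Pi$, and every fiber is identified with $\Lambda^2\Pi^*$. In our coordinates, the class of $w$ is parallel along $\R v$.

\begin{lem}\label{lem:normal}
There is $C>0$ such that $\|\nu(x')\|\le C\|\nu(x)\|$ for any two points $x,x'$ of a photon and any parallel section $\nu$ of this line bundle.
\end{lem}

\begin{proof}
Choose $f$ in a fixed compact subset of $\Xc$ with $f(v)=x$ and $f(uv)=x'$ for some $u\in(0,1]$. By Lemmas~\ref{lem:graph} and~\ref{lem:twice}, $\psi(\cdot,0)$ has a second-order expansion at points arbitrarily close to $0$. Apply Proposition~\ref{prop:char} to the corresponding translates of $f$, and pass to the limit. We get a bounded null vector $w'\in w+v^\perp$ such that $(-\varepsilon',\varepsilon')w'$ lies in the graph, with $\varepsilon'$ uniform. After shrinking $\varepsilon'$, the segment $uv+(-\varepsilon',\varepsilon')w'$ lies in $W$. By Lemma~\ref{lem:basic}.(2), the norm of $df(w')$ at $x'$ is bounded above. The norm of its class at $x$ is bounded below.
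\end{proof}

Since $x$ and $x'$ can be exchanged, Lemma~\ref{lem:normal} also gives a lower bound. This is what we use now.

\begin{prop}\label{prop:rescale}
Let $f\in\Xc$, and assume that $\psi(y,0)=Q(y)+o(|y|^2)$. Then the frames $f\circ\delta_\lambda$, based at $v$, form a bounded set for $\lambda\in(0,1]$.
\end{prop}

\begin{proof}
Let $(\ell_\lambda,b_\lambda)$ be the data of $f\circ\delta_\lambda$ with respect to a bounded frame. The frames $f\circ\delta_\lambda$ extend along segments of fixed length centered at $v$ in the following directions: along $v$; along the null directions of $S\cap V_1$, by assumption; and along $w$, by Proposition~\ref{prop:char}. These directions span $S$, so $\ell_\lambda$ and $b_\lambda$ are bounded by Lemma~\ref{lem:basic}.(2).

The conformal factor of $\ell_\lambda$ is comparable to the product of $|\ell_\lambda v|$ and of the norm of the class of $df(w)$ at $\lambda^2v$. The first factor is bounded below because $F(f\circ\delta_\lambda,v)\to1$ as $\lambda\to0$. The second is bounded below by Lemma~\ref{lem:normal}. So $\ell_\lambda^{-1}$ is bounded.
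\end{proof}

\section{Paraboloids and diamonds}\label{sec:par}

For a quadratic form $Q$ on $S\cap V_1$, let $\Zc(Q)$ be the set of $f\in\Xc$ that extend along
\[
\mathcal P_Q=\{(u,y,0):u>Q(y)\}
\]
with singular boundary. In Proposition~\ref{prop:rescale}, every limit of $f\circ\delta_\lambda$ as $\lambda\to0$ belongs to $\Zc(Q)$, by Lemma~\ref{lem:basic}.(3). The goal of this section is to prove:

\begin{prop}\label{prop:diamond}
If $f\in\Zc(Q)$, then the universal cover of the leaf of $f$ is conformal to the diamond $\D_S$.
\end{prop}

\subsection{Compactness}
If $\Zc(Q)\ne\varnothing$, then $Q$ is positive on nonzero null vectors. Indeed, it is nonnegative there by Lemma~\ref{lem:graph}.(3), and a zero would give an entire photon. We call such forms \emph{null-positive}.

Two kinds of conformal maps fix $v$ and preserve the hyperplane $\{t=0\}$. The first are the linear maps $(u,y,t)\mapsto(u,\ell_1y,\rho t)$, where $\ell_1$ is conformal with factor $\rho$. The second are the maps \eqref{eq:conf} with $\ell=1$ and $b=cv$, which act on the hyperplane by $(u,y)\mapsto(u+c\q(y),y)$. We say that two forms are \emph{equivalent} if their paraboloids are related by a composition of such maps.

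\begin{lem}\label{lem:cpt}
\begin{enumerate}
\item If $Q$ ranges over a compact set of null-positive forms, the union of the sets $\Zc(Q)$ is compact.
\item There is a compact set of null-positive forms containing a form equivalent to each $Q$ with $\Zc(Q)\ne\varnothing$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f\in\Zc(Q)$ have data $(\ell,b)$ with respect to a bounded frame, chosen so that $\ell$ preserves $\R v$. Then $\ell v=\mu v$ and $\ell y=\ell_1y+p(y)v$ with $\ell_1$ conformal, and $(\mu,\ell_1,p)$ determines $\ell$. For a null vector $e\in S\cap V_1$ and $c\in\R$, intersecting the line $v+\R(cv+e)$ with the paraboloid gives
\[
F(f,cv+e)=\sqrt{c^2+4Q(e)} .
\]
By Lemma~\ref{lem:basic}.(1), we get $|\mu|\asymp1$, $|\ell_1e|^2\asymp Q(e)$ and $p(e)^2\le CQ(e)$, with constants independent of $Q$.

In particular $Q\circ\ell_1^{-1}\asymp|\cdot|^2$ on null vectors. A form is determined by its values on null vectors up to a multiple of $\q$, so (2) follows.

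In the situation of (1), these estimates bound $\ell$ and $\ell^{-1}$. By \eqref{eq:rule}, the form $\langle b,\cdot\rangle$ is bounded on $v^\perp$. So $f$ is the composition of a bounded frame with the map \eqref{eq:conf} with data $(1,cv)$, for some $c\in\R$. This bounded frame belongs to $\Zc(Q+c\q)$, and is defined on a fixed neighbourhood of $v$. Hence $Q+c\q<1$ on a fixed neighbourhood of $0$. As $\q(y)$ is indefinite, $c$ is bounded. The union is thus bounded, and it is closed by Lemma~\ref{lem:basic}.(3).
\end{proof}

\subsection{Moving the paraboloid}
Write $Q(y)=\frac12\langle By,y\rangle$ with $B$ self-adjoint for $\q$, and set $Q_t(y)=\frac12\langle B(1+tB)^{-1}y,y\rangle$. For $y_0\in S\cap V_1$ and $\lambda>0$, the maps
\begin{equation}\label{eq:gal}
z\longmapsto(Q(y_0),y_0,0)+n_{By_0}\delta_\lambda z
\end{equation}
preserve $\mathcal P_Q$, and each point of $\mathcal P_Q$ is the image of $v$ under one of them. So $\Zc(Q)$ is stable under precomposition by these maps.

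\begin{lem}\label{lem:evol}
Let $Q$ range over a compact set of null-positive forms. There is $\varepsilon>0$ such that each $f\in\Zc(Q)$ extends along $\{|t|<\varepsilon,\ u>Q_t(y)\}$, and $f(\cdot+tw)\in\Zc(Q_t)$ for $|t|<\varepsilon$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:cpt} and Proposition~\ref{prop:char}, there is $\varepsilon>0$ such that each frame of $\Zc(Q)$ extends along $\{(u,0,t):0<u\le1,\ |t|<\varepsilon\}$ and does not extend to $u=0$. We apply this to the compositions of $f$ with the maps \eqref{eq:gal}. It shows that $f$ extends along the half-lines in the direction $v$ above the points
\[
\big(Q(y_0)+\tfrac t2\q(By_0),\ (1+tB)y_0,\ t\big),
\]
and that these points are singular. For small $t$, they form the graph of $Q_t$.
\end{proof}

\begin{lem}\label{lem:round}
If $\Zc(Q)\ne\varnothing$, then $Q$ is equivalent to $Q_0:=|\cdot|^2$.
\end{lem}

\begin{proof}
By Finsler's lemma, a null-positive form becomes positive definite after adding a suitable multiple of $\q$. So $B$ is diagonal in a $\q$-orthogonal basis. Its eigenvalues $\lambda_i$ on the positive basis vectors and $\mu_j$ on the negative ones can be ordered as
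\[
\lambda_1\ge\dots\ge\lambda_m>\mu_1\ge\dots\ge\mu_n .
\]
The larger of the two ratios
\[
\frac{\lambda_1-\lambda_m}{\lambda_m-\mu_1},\qquad\frac{\mu_1-\mu_n}{\lambda_m-\mu_1}
\]
is a continuous function of $Q$, invariant under equivalence. By Lemma~\ref{lem:cpt}, it attains its maximum on the set of forms with $\Zc(Q)\ne\varnothing$. By Lemma~\ref{lem:evol}, this set is stable under $Q\mapsto Q_t$ for small $t$ of either sign. This operation replaces each eigenvalue $\lambda$ by $\lambda/(1+t\lambda)$. So it multiplies the two ratios by
\[
\frac{1+t\mu_1}{1+t\lambda_1}\qquad\text{and}\qquad\frac{1+t\lambda_m}{1+t\mu_n}.
\]
Both factors have nonzero derivative at $t=0$, so the maximum is $0$. Thus $B$ always has exactly two eigenvalues, and $Q$ is equivalent to $Q_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:diamond}]
Let $M'$ be a closed manifold covered by $\D_S$. It has no entire photon, so the results above apply to it. In particular the analogous set $\Zc'(Q_0)$ is compact and nonempty. Let $\mathcal E$ be the set of germs $f'\circ f^{-1}$ at $f(v)$, where $f\in\Zc(Q_0)$ and $f'\in\Zc'(Q_0)$.

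Let $f\in\Zc(Q)$ and $f'\in\Zc'(Q)$ for any $Q$, and let $z\in\mathcal P_Q$. The germ of $f'\circ f^{-1}$ at $f(z)$ belongs to $\mathcal E$: precompose $f$ and $f'$ with the same map \eqref{eq:gal}, and then with the same equivalence, given by Lemma~\ref{lem:round}.

By Lemmas~\ref{lem:cpt} and~\ref{lem:evol}, each element of $\mathcal E$ therefore extends to a ball of uniform radius in its leaf, and all the germs of this extension are in $\mathcal E$. Hence it can be continued along every path of the leaf. We get a conformal map from the universal cover of the leaf to $\D_S$. By compactness, its differential and the inverse of its differential are bounded for the complete metrics coming from $Y$ and $M'$. So it is a covering map, hence a diffeomorphism.
\end{proof}

\section{Dynamics of the photon flow}\label{sec:rec}

We now show that the limit leaves of the previous section account for all the leaves. Frames are again elements of $\Gc$. They restrict to frames of leaves on each symplecton.

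\begin{prop}\label{prop:dense}
For every symplecton $S$, the leaves covered by the diamond are dense in $Y$.
\end{prop}

\begin{proof}
We may assume that $v\in S$. Let $P'$ be the stabilizer in $P$ of $S$ and of the ray $\R_{>0}v$. The manifold $Y'=\Gc/P'$ is compact and fibers over $Y$. It is foliated by oriented photons. We consider a smooth flow following them backwards at unit speed.

\smallskip\noindent\emph{Step 1: almost every photon can be rescaled.}
Let $f$ be a frame with $\varphi_-(f,v)<0$. For small $y\in V_1$, let $\psi_f(y)=1/\varphi_-(f\exp(y),v)$ be the parameter of the backward endpoint of the photon through $f\exp(y)$ in the direction $v$. By Fact~\ref{fact:symp}.(3) and Lemma~\ref{lem:graph}, $\psi_f$ is convex in the directions of $V_1\cap\Cc$, which span $V_1$. Call $f$ \emph{good} if $\psi_f$ has a second-order expansion at $0$. By Lemma~\ref{lem:twice}, $f\exp(y)$ is good for almost every small $y$. By Fubini's theorem, almost every point of $Y'$ is the image of a good frame.

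Let $f$ be good. Using a dilation and Fact~\ref{fact:symp}.(2), we may assume that $\psi_f(0)=-1$ and $d\psi_f(0)=0$, without changing the image of $f$ in $Y'$. The frames
\[
f_\lambda=f\exp(-v)\delta_\lambda\exp(v),\qquad\lambda\in(0,1],
\]
project onto the forward orbit of the flow. By Proposition~\ref{prop:rescale}, their restrictions to any given symplecton containing $v$ are bounded. By Proposition~\ref{prop:diamond}, each accumulation point of this orbit lies over a leaf of $Y$ that is covered by the diamond.

\smallskip\noindent\emph{Step 2: the Jacobian.}
Write $f_\lambda=h_\lambda\ell_\lambda\exp\beta_\lambda$, with $h_\lambda$ bounded and $\ell_\lambda\in L\cap P'$. By Step 1 and Lemma~\ref{lem:basic}.(1), $\ell_\lambda$ is bounded above and below on each plane of $\Cc$ containing $v$. So it is bounded on $\R v\oplus V_1$, and its limits there are invertible by Fact~\ref{fact:symp}.(4). By Fact~\ref{fact:symp}.(2), $(\ell_\lambda)$ is relatively compact in $L$.

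Let $P''$ be the group generated by $P'$ and by the copy of $\SL(2,\R)$ attached to $\alpha$. Its Lie algebra is $\p''=\p'\oplus\R v$, and the orbit space of the flow is locally modelled on $G/P''$. Let $\chi$ be the absolute value of the determinant of the action of $P''$ on $\g/\p''$. This character is trivial on $\SL(2,\R)$ and on $\exp(\uu)$. The frames $f$ and $h_\lambda$ are bounded and differ by an element of $P''$, on which $\chi$ equals $\chi(\ell_\lambda)^{\pm1}$. So the Jacobian of the flow is bounded below along this forward orbit.

\smallskip\noindent\emph{Step 3: recurrence.}
Let $\Phi$ be the time-one map of the flow. By Step 2, $\sum_{n\ge0}\operatorname{Jac}\Phi^n=\infty$ almost everywhere. The integral of this sum over a wandering set is at most the volume of $Y'$, so wandering sets have measure zero. By the Poincar\'e recurrence theorem for conservative maps, almost every point of $Y'$ is an accumulation point of its own forward orbit. We conclude by Step 1.
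\end{proof}

A frame $f$ is \emph{normal on $S$} if $\varphi_\pm(f,\theta)=\pm|\theta|$ for all $\theta\in\Cc\cap S$.

\begin{cor}\label{cor:leaves}
Let $f\in\Gc$ and let $S$ be a symplecton.
\begin{enumerate}
\item On $\Cc\cap S$ one has $\varphi_\pm(f,\cdot)=A\pm\sqrt Q$, with $A$ linear and $Q$ standard.
\item If $f$ is normal on $S$, then so is $fa^\theta_t$, for every unit vector $\theta\in\Cc\cap S$ and every $t\in\R$.
\end{enumerate}
\end{cor}

\begin{proof}
Call a frame of a leaf \emph{adapted} if it extends along $\D_S$ and maps each maximal photon of $\D_S$ onto a maximal photon. By \eqref{eq:at} adapted frames are normal, so they form a bounded set. This set is closed by Lemmas~\ref{lem:brody} and~\ref{lem:basic}, and its image in $Y$ is dense by Proposition~\ref{prop:dense}. So every point of $Y$ has an adapted frame, and (1) follows from \eqref{eq:rule}.

If $f$ is normal on $S$, its restriction differs from an adapted frame by a linear conformal map preserving $|\cdot|$. Such a map preserves $\D_S$, so the restriction is adapted. Since $a^\theta_t$ preserves $\D_S$, we get (2).
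\end{proof}

\section{Rigidity}\label{sec:rig}

A frame is \emph{normal} if it is normal on every symplecton. In this section we show that normal frames exist, and use them to reduce $\Gc$ to $K_0$.

\subsection{Existence of normal frames}

\begin{lem}\label{lem:poly}
Let $\phi$ be a continuous function on $\Cc$ whose restriction to each plane of $\Cc$ is a homogeneous polynomial of degree $d$. Then $\phi$ is the restriction of a homogeneous polynomial of degree $d$ on $V$.
\end{lem}

\begin{proof}
These functions form an $L$-module $\mathcal F$. The eigenspace of $\ad h_v$ in $\lf$ for the eigenvalue $-1$ is abelian, and $X\mapsto[X,v]$ identifies it with $V_1$. The lines spanned by the vectors $\exp(X)v$ are dense in $\mathbb P(\Cc)$. In a basis taken from $V_1\cap\Cc$, the function $X\mapsto\phi(\exp(X)v)$ is a polynomial of degree at most $d$ in each coordinate. So $\mathcal F$ is finite-dimensional.

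Its dual is generated by the evaluation at $v$, which is an eigenvector of the parabolic subgroup $L_v$. So $\mathcal F$ is irreducible, and it equals its submodule of restrictions of polynomials.
\end{proof}

\begin{lem}\label{lem:std}
Let $Q$ be a quadratic form on $V$ that is positive on $\Cc$, and that agrees with a standard form on the null cone of each symplecton.
\begin{enumerate}
\item If $Q=|\cdot|^2$ on the planes of $\Cc$ containing a given vector, then $Q=|\cdot|^2$ on $\Cc$.
\item There is $\ell$ in the identity component of $L$ such that $Q\circ\ell=|\cdot|^2$ on $\Cc$.
\end{enumerate}
\end{lem}

\begin{proof}
We start with an observation. Suppose that $v$ is $Q$-orthogonal to $V_1$. Let $S$ be a symplecton containing $v$, with the coordinates of Section~\ref{sec:bdry}, and let $Q_S$ be the standard form given by the hypothesis. It differs from $Q|_S$ by a multiple of $\q$, so $v$ is also $Q_S$-orthogonal to $S\cap V_1$. The operator representing $Q_S$ with respect to $\q$ is a multiple of an isometric involution. It maps $v$ to a null vector orthogonal to $S\cap V_1$ and not to $v$, hence to a multiple of $w$. So it preserves $S\cap V_1$. Therefore $Q_S$ is standard on $S\cap V_1$, and $Q_S$ is determined by this restriction and by $Q_S(v)$.

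(1) Let $\Cc_0$ be the set of $\theta\in\Cc$ such that $Q=|\cdot|^2$ on the planes containing $\theta$. By the observation and the transitivity of $K_0$, if $\theta\in\Cc_0$ then $Q=|\cdot|^2$ on the null cone of each symplecton containing $\theta$. Let $\theta'$ be collinear with $\theta$, and $\theta''$ collinear with $\theta'$. Since $\R v\oplus V_1$ is abelian, $\theta$ and $\theta''$ commute, so they lie in a common symplecton. Thus $Q(\theta'')=|\theta''|^2$, which shows that $\theta'\in\Cc_0$. By Fact~\ref{fact:symp}.(1), $\Cc_0=\Cc$.

(2) We argue by induction on $\dim V$. The statement is clear for projective spaces and for Lorentzian Einstein universes. By Fact~\ref{fact:symp}.(2), we may assume that $Q(v)=1$ and that $v$ is $Q$-orthogonal to $V_1$. By the observation and Fact~\ref{fact:symp}.(3), the restriction of $Q$ to each $V'$ satisfies the hypothesis of the lemma. By induction and Fact~\ref{fact:symp}.(2), we may further assume that $Q=|\cdot|^2$ on $V_1\cap\Cc$. We conclude by (1).
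\end{proof}

The elements of $L$ preserving the norm on $\Cc$ form a compact subgroup containing $K_0$, hence equal to $K_0$. We write $\g_{\ge j}=\bigoplus_{i\ge j}\g_i$.

\begin{prop}\label{prop:normal}
The normal frames form a smooth principal subbundle of $\Gc$, with group $K_0\exp(\g_{\ge2})$. If $f$ is normal and $\theta\in\Cc$ is a unit vector, then each normal frame in the fiber of $fa^\theta_t$ has the form
\begin{equation}\label{eq:transport}
fa^\theta_t\exp(\beta)k,\qquad\text{with }k\in K_0,\ \beta\in\uu\ \text{ and }\ [\theta,\beta_1]=0,
\end{equation}
where $\beta_1$ is the component of $\beta$ in $\g_1$.
\end{prop}

\begin{proof}
Each plane of $\Cc$ lies in a symplecton. By Corollary~\ref{cor:leaves}.(1) and Lemma~\ref{lem:poly}, at each frame $\varphi_++\varphi_-$ is the restriction of a linear form and $F^2$ is the restriction of a quadratic form. By Lemma~\ref{lem:std}.(2) and \eqref{eq:rule}, each fiber contains a normal frame, which is unique up to $K_0\exp(\g_{\ge2})$. This subbundle is continuous, because $\varphi_\pm$ are.

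To prove \eqref{eq:transport} we may take $\theta=v$. By Corollary~\ref{cor:leaves}.(2), the frame $fa_t^v$ is normal on each symplecton containing $v$. By Lemma~\ref{lem:std}.(1), $F(fa^v_t,\cdot)=2|\cdot|$ on $\Cc$. So the normal frames of its fiber have the form $fa^v_t\exp(\beta)k$, and $\beta_1$ vanishes on $\R v\oplus V_1$. This means that the $h_v$-weights of $\beta_1$ are nonnegative. The weights of $[v,\beta_1]\in\lf$ are then at least $2$, so $[v,\beta_1]=0$.

It remains to prove smoothness. In a chart, we identify $M$ with an open subset of $\exp(\n)$ and frames with elements of $G$. Choose a continuous normal frame $x\,\ell(x)\exp\beta(x)$ over each point $x$, with $\beta(x)\in\g_1$. Fix $\theta\in\Cc$. By \eqref{eq:transport}, applied to the direction of $\ell(x)^{-1}\theta$, the class of $\ell(x\exp(t\theta))$ in $L/K_0$ is a smooth function of $t$, $\ell(x)$ and $\beta(x)$. So the map $x\mapsto\ell(x)K_0$ has continuous derivatives of all orders along the left-invariant vector field $\theta$.

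We now use a theorem of Katok--Spatzier \cite[Thm 2.1]{KS94}. Consider smooth vector fields whose iterated brackets span the tangent bundle, with spans of constant rank at each step. If a continuous function has continuous derivatives of all orders along each of these fields, then it is smooth. Applied to a basis of $V$ taken from $\Cc$, this shows that $x\mapsto\ell(x)K_0$ is smooth. Hence $F(x,\theta)$ is smooth in $x$. So is
\[
\varphi_+(x,\theta)+\varphi_-(x,\theta)=\frac d{dt}\Big|_{t=0}\log F(x\exp(t\theta),\theta).
\]
Thus the subbundle is smooth.
\end{proof}

\subsection{Reduction to $H$}
We need two consequences of Kostant's theorem \cite{Kos61}; see \cite{Yam93} and \cite[\S3.3]{CS09}. The first is the computation of $H_2(\n)$ when $\alpha$ is long. The second is the vanishing of $H^1(\n,\g)$ in degrees at least $2$.

\begin{fact}\label{fact:kostant}
\begin{enumerate}
\item The Lie algebra $\n$ is the quotient of the free Lie algebra on $V$ by the relations $[\theta,\theta']=0$, where $\theta,\theta'\in\Cc$ are collinear.
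\item Let $j\ge1$. Every derivation $\n\to\g$ mapping $V$ into $\g_j$ is of the form $[\,\cdot\,,b]$, for a unique $b\in\g_{j+1}$.
\end{enumerate}
\end{fact}

\begin{prop}\label{prop:reduction}
There is a principal $K_0$-subbundle of $\Gc$ on which $\omega$ takes values in $\h$.
\end{prop}

\begin{proof}
Let $f$ be a smooth local section of the bundle of normal frames. We still write $\omega$ for $f^*\omega$. For $\theta\in V$, let $X_\theta$ be the vector field with $\omega(X_\theta)\equiv\theta$ modulo $\p$. Differentiating \eqref{eq:transport} at $t=0$, and using that $\Cc$ spans $V$, we get
\[
\omega(X_\theta)\in\theta-\sigma\theta+\kk_0+E(\theta),
\]
where $E=\sum_{i\ge1}E_i$ is a field of linear maps with $E_i\colon V\to\g_i$, and where
\begin{equation}\label{eq:E1}
[\theta,E_1(\theta)]=0\qquad\text{for all }\theta\in\Cc .
\end{equation}
We remove the components $E_j$ one at a time. Assume that $E_i=0$ for all $i<j$.

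Let $\theta,\theta'\in\Cc$ be collinear. The Maurer--Cartan equation reads
\begin{equation}\label{eq:MC}
\omega([X_\theta,X_{\theta'}])=X_\theta\,\omega(X_{\theta'})-X_{\theta'}\,\omega(X_\theta)+[\omega(X_\theta),\omega(X_{\theta'})].
\end{equation}
Since $[\theta,\theta']=0$, the right-hand side lies in $V\oplus\p$. So at each point, $[X_\theta,X_{\theta'}]$ equals $X_z$ for some $z\in V$, and the left-hand side lies in $\h+\g_{\ge j}$. The two derivative terms lie in this subspace too. Reducing \eqref{eq:MC} modulo $\h+\g_{\ge j}$ gives
\[
c:=[\theta,E_j(\theta')]-[\theta',E_j(\theta)]\in(\h+\g_{\ge j})\cap\g_{j-1}.
\]
If $j\ge2$ this space is zero. If $j=1$ it is $\kk_0$, and polarizing \eqref{eq:E1} gives $c=2[\theta,E_1(\theta')]$. Taking $\theta=v$, the space $[v,\g_1]$ lies in the sum of $\R h_v$ and of the eigenspace of $\ad h_v$ for the eigenvalue $1$. So $\ad c$ has real spectrum, and $c\in\kk_0$ forces $c=0$.

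Thus $c=0$ in all cases. By Fact~\ref{fact:kostant}.(1), $E_j$ extends at each point to a derivation $\n\to\g$. By Fact~\ref{fact:kostant}.(2), $E_j=[\,\cdot\,,b]$ for a unique smooth function $b$ with values in $\g_{j+1}$. The section $f\exp(-b)$ is normal, and replacing $f$ by it adds $[b,\theta]$ to $\omega(X_\theta)$ modulo $\g_{\ge j+1}$. So this section has $E_i=0$ for all $i\le j$.

After finitely many steps we obtain $E=0$. Then $\omega(X_\theta)\in\h$ for all $\theta\in V$. The fields $X_\theta$ generate the tangent bundle by brackets, so $\omega$ takes values in $\h$ by the Maurer--Cartan equation.

The condition $E=0$ is preserved when the section is multiplied by a $K_0$-valued function. By the uniqueness of $b$, it is destroyed when the section is multiplied by a nontrivial function with values in $\exp(\g_{\ge2})$. So the local sections with $E=0$ define a $K_0$-subbundle.
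\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Kobayashi pseudometric vanishes along an entire photon, so (1) implies (2). If (2) holds, the pseudometric dominates a multiple of the Riemannian distance by Lemma~\ref{lem:brody}.(1), so (1) holds.

Assume (2). In a chart, a local section of the subbundle of Proposition~\ref{prop:reduction} takes values in a coset $gH$. Composing the chart with $g^{-1}$, we obtain an atlas of $M$ with values in $\D$ and transition maps in the group $HK_0$. This group preserves a Riemannian metric on $\D$. As $M$ is closed, its developing map is a local isometry between complete manifolds, hence a covering map onto $\D$. This gives (3).

Assume (3). The group $H$ acts properly on $\D$, so by \eqref{eq:at} the points $\exp(\pm\theta)o$ are not in $\D$ when $\theta\in\Cc$ is a unit vector. By homogeneity, $\D$ is $\Rc$-proper. An entire photon of $M$ would develop onto a photon minus a point in a translate of $\D$. So (2) holds.
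\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:domains}]
We have seen that $\D$ is $\Rc$-proper and divisible. Conversely, let $\Gamma$ divide an $\Rc$-proper domain $\Omega$. The group $\Gamma$ is finitely generated, so by Selberg's lemma we may assume that it acts freely. The closed manifold $\Gamma\backslash\Omega$ has no entire photon, and its developing image is $\Omega$. By Theorem~\ref{thm:main}, $\Omega$ is a translate of $\D$.

Assume now that $N$ is not a Nagano space. Then $V_{-1}$ is nonzero and contains some $e\in\Cc$. Translate $\D$ by the element of $\SL(2,\R)$ that maps the points $-1,0,1$ of the photon $\exp(\R v)o$ to $0,1,\infty$. This translate contains $\exp(v)o$ and is invariant under the $\delta_\lambda$. It contains $\exp(v)\exp(te)o$ for $|t|<\varepsilon$, hence $\exp(\lambda^2v)\exp(te)o$ for $|t|<\varepsilon/\lambda$. Letting $\lambda\to0$, we see that its closure contains a whole photon.
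\end{proof}

\end{document}
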